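\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\W}{\mathsf{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
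\title{On the noetherian property for compact quantum groups of Kac type.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Hopf algebra of a compact matrix quantum group of Kac type is noetherian whenever its Gelfand-Kirillov dimension is finite. For these Hopf algebras this answers questions of Brown-Zhang and of Andruskiewitsch-Heckenberger-Vendramin. The main step is a result about an ordinary compact Lie group: every unitary fiber functor on its representations factors through a closed subgroup with abelian identity component. In particular, a compact Lie group with non-abelian identity component has no ergodic action of full multiplicity on a factor.
\end{abstract}

\section{Introduction.}
If the group algebra of a finitely generated group has finite Gelfand-Kirillov dimension, then the group is virtually nilpotent by Gromov's theorem \cite{gromov}, and so the algebra is noetherian. Brown and Zhang \cite[Question 3.1]{bz} ask whether every affine Hopf algebra of finite Gelfand-Kirillov dimension is noetherian. The question reappears in \cite[Section 4.2]{htwz}, where the opposite implication, from noetherian to affine, is proved under the same growth condition. It is asked for cosemisimple Hopf algebras in \cite[Question 68]{ahv}. Positive answers have come from structure theorems for particular classes, such as the connected Hopf algebras in characteristic zero \cite{zhuang}.

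We consider the Hopf $*$-algebras of compact matrix quantum groups of Kac type. These are the Hopf $*$-algebras with $S^2=Id$ that are generated by the coefficients of one finite dimensional unitary comodule \cite{nt}. They are affine and cosemisimple, and they include both the group algebras of finitely generated groups and the algebras $\Oc(K)$ of representative functions on compact Lie groups. Their growth was studied in \cite{bv} and \cite{dpr}. Our main result, Theorem \ref{main}, says that such an algebra is noetherian if its Gelfand-Kirillov dimension is finite. We do not settle the question for quantum groups that are not of Kac type, nor for general cosemisimple Hopf algebras.

There is already a difficulty for the twists of $\Oc(K)$ by unitary $2$-cocycles. These have the same growth as $\Oc(K)$, but their multiplication is only as explicit as the cocycle. Landstad \cite{landstad} and Wassermann \cite{w2} showed that the cocycles classify the ergodic actions of $K$ of full multiplicity; equivalently, they classify the unitary fiber functors on $\Rep K$. One expects every cocycle to come from a closed subgroup with abelian identity component, as is the case for $SU(2)$ by \cite{w3}; see \cite{eg} for related questions about algebraic groups. To our knowledge this has been open for general $K$. We prove it in Theorem \ref{toral}, for all indecomposable unitary module categories with finitely many simple objects.

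The proof uses the trace on $\Rep K$ defined by such a module category. This trace is represented by a stable anti-Yetter-Drinfeld module over $\Oc(K)$, as in \cite{shapiro}, i.e., by a family of equivariant bundles over conjugacy classes. The character of this module obeys a reciprocity law that exchanges its two variables. Reciprocity bounds the character of a generic fiber by the Weyl density, which vanishes at the identity, and stability then forces the fiber to be zero.

The paper is organized as follows. In Section \ref{modules} we attach an algebra to a module category and list the operations under which it stays noetherian. Section \ref{lie} treats compact Lie groups. In Section \ref{growth} we lower the degree of growth of a tensor category by passing to neutral components of gradings and splitting off a compact Lie group; here we adapt the harmonic function approach to Gromov's theorem \cite{kleiner,ozawa,eo}. Section \ref{final} assembles the induction.

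We work over $\C$. A \emph{tensor category} is a rigid C$^*$-tensor category with simple unit $\one$, direct sums and subobjects \cite{nt}. Subcategories are full and closed under tensor products, conjugates, sums and subobjects. We write $X\prec Y$ if $X$ embeds in $Y$, $d_X$ for the intrinsic dimension, and $\tr$ for the normalized categorical trace; the sign $\ot$ between objects is often omitted. The subcategory $\Cc_{ad}$ generated by the $X\bar X$, $X$ simple, is the neutral component of the universal grading of $\Cc$ \cite{egno}. Gradings are faithful. A Q-system $A$ is assumed to satisfy $\Hom(\one,A)=\C$, so that its bimodules form a tensor category ${_A\Cc_A}$. Until the last section, noetherian means left noetherian.

\section{Finite modules and their algebras.}\label{modules}
Our induction replaces a category by a Morita equivalent one, which need not have a fiber functor. We therefore allow a more general input.

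\begin{definition}
A finite module over $\Cc$ is a unitary tensor functor $F$ from $\Cc$ to the finite dimensional $I\times I$-graded Hilbert spaces, where $I$ is a finite non-empty set and $(E\ot E')_{ik}=\bigoplus_j E_{ij}\ot E'_{jk}$. It is indecomposable if for all $i,j$ some $F(X)_{ij}$ is non-zero.
\end{definition}

This is the same as a unitary module category $\Mc$ with simple objects indexed by $I$. Every finite module is a direct sum of indecomposable ones.

For finite modules $F$ and $G$ let
$$H(F,G)=\bigoplus_{X\in\Irr\Cc}F(X)^*\ot G(X).$$
It is spanned by symbols $[\phi|v]$, with $\phi\in F(X)^*$, $v\in G(X)$ and $X$ any object, subject to $[\phi\circ F(f)|v]=[\phi|G(f)v]$. It is a unital algebra with $[\phi|v][\psi|w]=[\phi\psi|vw]$. Here $vw$ is the projection of $v\ot w$ to $G(XY)\subset G(X)\ot_\C G(Y)$, and $\phi\psi$ is the restriction of $\phi\ot\psi$ to $F(XY)$. The algebra $H(F)=H(F,F)$ is the face algebra of \cite{hayashi,ostrik}. When $F$ is the forgetful functor on the representations of a compact quantum group, $H(F)$ is its Hopf algebra.

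We use two facts from ring theory. A ring that is strongly graded by a polycyclic-by-finite group is noetherian if its neutral component is \cite{bell}. If a compact group $K$ acts rationally on a noetherian algebra $R$ then $R^K$ is noetherian, since averaging gives $RJ\cap R^K=J$ for every left ideal $J$ of $R^K$.

\begin{lemma}\label{operations}
Let $F$ be a finite module over $\Cc$.
\begin{enumerate}
\item For a Q-system $A\in\Cc$ there is a finite module $F'$ over ${_A\Cc_A}$ such that $H(F')$ is Morita equivalent to $H(F)$.
\item If $\Cc$ is graded by a polycyclic-by-finite group and $H(F|_{\Cc_e})$ is noetherian, then so is $H(F)$.
\item If $\Cc=\Dc\boxtimes\Dc'$ with $\Irr\Dc'$ finite and $H(F|_\Dc)$ is noetherian, then so is $H(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
An $H(F)$-module is an $I\times I$-graded vector space $E$ with natural, unital and multiplicative maps $F(X)\ot E\to E\ot F(X)$. In other words it is a $\Cc$-module functor from $\Mc$ to its ind-completion. The passage from $\Mc$ to the category ${_A\Mc}$ of $A$-modules in $\Mc$ is a $2$-equivalence between module categories over $\Cc$ and over ${_A\Cc_A}$, whose inverse is given by the dual Q-system. It commutes with ind-completion and preserves unitarity. It preserves finiteness since each simple $A$-module is a summand of some $A\ot m$ with $m$ simple. This proves the first claim.

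The product of the spans of the symbols for $X$ and for $Y$ is the span of the symbols for $XY$. As $\one\prec X\bar X$, a grading of $\Cc$ gives a strong grading of $H(F)$, whence the second claim. In the third, $H(F)$ is a finitely generated module over $H(F|_\Dc)$.
\end{proof}

\section{Finite modules over a compact Lie group.}\label{lie}
In this section $L$ is a compact Lie group with identity $e$, and $F$ is an indecomposable finite module over $\Rep L$. We write $\sigma$ for the flip in $\Rep L$, $\pi_V$ and $\chi_V$ for the action on $V$ and its character, and $L_g$ for the centralizer of $g$. Fix a faithful representation $V_0$ containing $\one$ and put $\nu=\chi_{V_0}/\dim V_0$, so that $|\nu(g)|<1$ for $g\neq e$.

\subsection{The trace of a finite module.}
Let $Z(W)=\bigoplus_i F(W)_{ii}$. Exchanging the factors in $\bigoplus_{i,j}F(V)_{ij}\ot F(W)_{ji}$ gives natural unitaries $\tau_{V,W}:Z(VW)\to Z(WV)$ with
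\begin{equation}\label{cyclic}
\tau_{UV,W}=\tau_{V,WU}\,\tau_{U,VW},\qquad \tau_{V,\one}=\tau_{\one,V}=Id.
\end{equation}
Set $R_{V,W}=Z(\sigma_{W,V})\tau_{V,W}$, a unitary operator on $Z(VW)$. The next Lemma is a unitary version, for the Hopf algebra $\Oc(L)$, of the description of representable traces by stable anti-Yetter-Drinfeld modules \cite[Corollary 2.9]{shapiro}.

\begin{lemma}\label{fibers}
There are unitary representations $M_g$ of the groups $L_g$, compatible with conjugation, and a natural decomposition over the conjugacy classes
\begin{equation}\label{decomp}
Z(W)=\bigoplus_{[g]}(W\ot M_g)^{L_g}
\end{equation}
such that $R_{V,W}$ acts on $(V\ot W\ot M_g)^{L_g}$ as $\pi_V(g)\ot 1\ot 1$. The element $g$ acts trivially on $M_g$.
\end{lemma}
\begin{proof}
Let $M=\bigoplus_{W\in\Irr}\bar W\ot Z(W)$, with the inner product that makes the natural isomorphism $Z(W)\simeq(W\ot M)^L$ unitary. Being natural in $W$, the operator $R_{V,W}$ comes from an $L$-equivariant unitary $u_V$ on $V\ot M$. The $u_V$ are natural in $V$, and \eqref{cyclic} gives $u_{UV}=u_Vu_U$. So their matrix coefficients define a $*$-representation of $\Oc(L)$, and thus of $C(L)$, on the completion of $M$. By equivariance it is covariant for conjugation.

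Class functions commute with $L$, so they preserve the finite dimensional isotypic components of $M$ and are simultaneously diagonalizable. Each joint eigenspace is supported on one conjugacy class $[g]$. By the imprimitivity theorem it is induced from a representation $M_g$ of $L_g$. Frobenius reciprocity gives \eqref{decomp} and the formula for $R_{V,W}$.

Since $R_{V,\one}=Id$, the operator $\pi_V(g)\ot 1$ fixes $(V\ot M_g)^{L_g}$ pointwise. Every irreducible representation of $L_g$ occurs in some $V$, and the last claim follows.
\end{proof}

Define a bilinear form on the span of the characters of $L$ by the finite sums
\begin{equation}\label{theta}
\Theta(\phi,\chi_W)=\sum_{[g]}\phi(g)\dim(W\ot M_g)^{L_g},
\end{equation}
and let $\psi^\vee(g)=\psi(g^{-1})$. The following reciprocity law is an analogue of the modular invariance of torus partition functions, see \cite{frs}.

\begin{lemma}\label{reciprocity}
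We have $\Theta(\phi,\psi)=\Theta(\psi^\vee,\phi)$.
\end{lemma}
\begin{proof}
Let $r:\one\to V\bar V$ be the usual coevaluation and $\bar r=\sigma r$. By Lemma \ref{fibers} the operator
$$D_V=Z(r^*\ot 1)\,R_{V,\bar VW}\,Z(r\ot 1)$$
on $Z(W)$ acts on the summand of $[g]$ by $\chi_V(g)$. So its trace is $\Theta(\chi_V,\chi_W)$.

Write the $i$-th component of $F(r)$ as $\sum_{j,\alpha}v_\alpha\ot v'_\alpha$, where $v_\alpha$ runs over an orthonormal basis of $F(V)_{ij}$. By the conjugate equations the $v'_\alpha$ form a basis of $F(\bar V)_{ji}$ and
\begin{equation}\label{dualbasis}
F(\bar r^*)(v'_\alpha\ot v)=\langle v,v_\alpha\rangle.
\end{equation}
For $w\in F(W)_{ii}$ we have $\tau_{V,\bar VW}Z(r\ot1)w=\sum_{j,\alpha}v'_\alpha\ot w\ot v_\alpha$. Since $(r^*\ot1)\sigma_{\bar VW,V}=(\bar r^*\ot 1)(1\ot\sigma_{W,V})$, it follows that
\begin{equation}\label{dv}
D_Vw=\sum_{j,\alpha}\big(\langle-,v_\alpha\rangle\ot1\big)F(\sigma_{W,V})(w\ot v_\alpha),
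\end{equation}
and the terms with index $j$ lie in $F(W)_{jj}$. Only $j=i$ contributes to the trace, so
$$\Theta(\chi_V,\chi_W)=\sum_i\sum_{v,w}\big\langle F(\sigma_{W,V})(w\ot v),\,v\ot w\big\rangle,$$
with $v,w$ running over orthonormal bases of $F(V)_{ii}$ and $F(W)_{ii}$. As $F(\sigma_{V,W})=F(\sigma_{W,V})^*$, we obtain $\Theta(\chi_W,\chi_V)=\overline{\Theta(\chi_V,\chi_W)}$. By \eqref{theta} the latter is $\Theta(\chi_V^\vee,\chi_W)$.
\end{proof}

\subsection{The fiber at the identity.}
Call a graded map $f:F(V)\to F(W)$ \emph{transparent} if $F(\sigma_{W,U})(f\ot1)=(1\ot f)F(\sigma_{V,U})$ for all $U$. Call $F$ \emph{minimal} if every transparent map comes from a morphism of $\Rep L$.

\begin{lemma}\label{minimal}
There is a closed subgroup $L'\subset L$ and a minimal finite module $F'$ over $\Rep L'$ with $F\simeq F'\circ\Res$. If $F$ is minimal then $M_e$ is a non-zero trivial representation of $L$.
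\end{lemma}
\begin{proof}
Transparent maps include the images of morphisms, and they are closed under composition, adjoints and tensor products. Take them as morphisms between the objects of $\Rep L$ and add subobjects. The result is a rigid C$^*$-tensor category with the symmetry $F(\sigma)$ and trivial twist. Its unit is simple since $F$ is indecomposable. By the Doplicher-Roberts theorem \cite{dr} it is $\Rep L'$ for a compact group $L'$. The symmetric functor $\Rep L\to\Rep L'$ is restriction along a homomorphism $L'\to L$, which is injective since every object is a summand of a restricted one. The evident extension $F'$ of $F$ is minimal.

For $W=\one$, formula \eqref{dv} says that $D_{V_0}$ has the matrix $(\dim F(V_0)_{ij})$. The sum of the entries of its $n$-th power is $\dim F(V_0^{\ot n})$, which is at least the number of irreducible summands of $V_0^{\ot n}$. These summands have dimension bounded by a polynomial in $n$, so the spectral radius of $D_{V_0}$ is at least $\dim V_0$. Its eigenvalues have the form $\chi_{V_0}(g)$ with $M_g\neq0$. Hence $M_e\neq0$.

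Now let $\xi=(\xi_i)\neq0$ lie in the summand $(W\ot M_e)^L$ of $Z(W)$. Then $R_{V,\bar VW}$ fixes $Z(r\ot1)\xi$, that is
$$\tau_{V,\bar VW}Z(r\ot1)\xi=Z\big((1\ot\sigma_{V,W})(\bar r\ot1)\big)\xi.$$
The $j$-th component of $F(\bar r)$ is $\sum_{i,\alpha}v'_\alpha\ot Q_{ij}v_\alpha$ for some operators $Q_{ij}$ on $F(V)_{ij}$. By \eqref{dualbasis} the matrix of $Q_{ij}$ is inverse to a Gram matrix of the $v'_\alpha$, so $Q_{ij}$ is positive and invertible. Comparing the coefficients of $v'_\alpha$ gives
$$\xi_i\ot v=F(\sigma_{V,W})(Q_{ij}v\ot\xi_j),\qquad v\in F(V)_{ij}.$$
Taking norms, and using indecomposability, we see that no $\xi_i$ is zero and that $Q_{ij}=\|\xi_i\|/\|\xi_j\|$. So $(\xi_i/\|\xi_i\|)$ is a non-zero transparent map $F(\one)\to F(W)$. If $F$ is minimal and $W$ is irreducible, this forces $W=\one$.
\end{proof}

Thus for minimal $F$, if functions $\phi_n$ in the span of the characters tend pointwise to $\lambda$ at $e$ and to $0$ elsewhere, then \eqref{theta} gives
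\begin{equation}\label{limit}
\Theta(\phi_n,\psi)\longrightarrow\lambda\dim M_e\int_L\psi,\qquad 0<\dim M_e<\infty.
\end{equation}

\subsection{The generic fibers.}
We can now prove the central result of the paper.

\begin{theorem}\label{toral}
Every indecomposable finite module over $\Rep L$ factors through the restriction to a closed subgroup with abelian identity component.
\end{theorem}
\begin{proof}
By Lemma \ref{minimal} it suffices to derive a contradiction when $F$ is minimal and the identity component $L^0$ is non-abelian.

Let $T\subset L^0$ be a maximal torus, $C$ its centralizer in $L$, and $\W=N_L(T)/C$. Then $C\cap L^0=T$ and the finite group $\W$ acts faithfully on $T$. If no root is trivial on $t\in T$ then $T$ is the identity component of $L_t$, so $L_t\subset N_L(T)$. Therefore we can choose a $\W$-stable set $\alpha_1,\dots,\alpha_N$ of non-trivial characters of $T$ such that $L_t=C$ whenever no $\alpha_i(t)$ equals $1$. Put
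$$\delta=\prod_i(2-\alpha_i-\alpha_i^{-1}),\qquad\delta^+=\prod_i(2+\alpha_i+\alpha_i^{-1}),\qquad T'=\{t:\delta(t)\neq0\}.$$
A conjugacy class of $L$ that meets $T'$ does so in one free $\W$-orbit.

For a trigonometric polynomial $f$ on $T$ let $\tilde f$ be the class function on $L$ that vanishes off $L^0$ and equals $\sum_{w\in\W}wf$ on $T$. It is a linear combination of characters induced from $L^0$. By the Weyl integration formula $\int_L\tilde f$ is a fixed positive multiple of $\int_TfJ$, where $J=\prod|1-\alpha|$ over the roots. Note that $J(e)=0$.

For $t\in T'$ and a character $\chi$ of $T$, let $\mu(t,\chi)$ be the sum over $w\in\W$ of the multiplicities of $w\chi$ in $M_t$. Since the spaces \eqref{decomp} are finite dimensional, $\sum_t\mu(t,\chi)<\infty$ for each $\chi$. If $f$ is divisible by $\delta$ and $h$ is any trigonometric polynomial, then \eqref{theta} becomes the finite sum
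\begin{equation}\label{torus}
[C:T]\,\Theta(\tilde f,\tilde h)=\sum_{t\in T'}\sum_\chi\mu(t,\chi)f(t)\int_Th\chi.
\end{equation}

\emph{A bound on one fiber.} Fix $t_0\in T'$ and consider the formal Fourier series $a=\sum_\chi\mu(t_0,\chi)\chi$. Let $f\geq0$ be a trigonometric polynomial divisible by $\delta$, and put
$$h_n(t)=\delta(t)\nu(tt_0^{-1})^n,\qquad k_n(t)=\delta^+(t)\nu(t)^n.$$
The Fourier coefficients of $k_n$ dominate the absolute values of those of $h_n$. So by Lemma \ref{reciprocity} and \eqref{torus},
$$|\Theta(\tilde h_n,\tilde f)|=|\Theta(\tilde f^\vee,\tilde h_n)|\leq\Theta(\tilde f^\vee,\tilde k_n)=\Theta(\tilde k_n,\tilde f).$$
By \eqref{torus} the left side tends to $[C:T]^{-1}\delta(t_0)\,|\int_Tfa|$, the integral being taken term by term. By \eqref{limit} the right side tends to a fixed multiple of $\int_TfJ$. Hence there is a constant $c$ with
\begin{equation}\label{bound}
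\Big|\int_Tf_1\,\delta a\Big|\leq c\int_Tf_1\,\delta J
\end{equation}
for all trigonometric polynomials $f_1\geq0$. It follows that $c\,\delta J\pm\mathrm{Re}(\delta a)$ and $c\,\delta J\pm\mathrm{Im}(\delta a)$ are positive measures, so $\delta a$ is the Fourier series of a bounded function. Its coefficients are integers, and therefore only finitely many of them are non-zero.

\emph{The use of stability.} Let $l_0=4^N|\W|$, and let $T''\subset T'$ consist of the $t$ with $\alpha_i(t)^l\neq1$ for all $i$ and all $1\leq l\leq l_0$. We claim that $a$ is a finite sum if $t_0\in T''$.

As $t_0$ acts trivially on $M_{t_0}$, the coefficients of $a$ are supported on the union of the subgroups $\Lambda_w=\{\chi:\chi(wt_0)=1\}$, $w\in\W$. Now $\delta$ is a product of $2N$ factors $1-\alpha$ with $\alpha=\alpha_i^{\pm1}$. Suppose that $a$ is infinite and multiply it by these factors one at a time. We reach an infinite series $s$ such that $(1-\alpha)s$ is finite. The support of $s$ then contains a half-line in the direction $\alpha$ or $\alpha^{-1}$. It is also covered by at most $l_0$ cosets of the groups $\Lambda_w$. Among $l_0+1$ consecutive points of the half-line two lie in the same coset, so $\alpha(wt_0)^l=1$ for some $w$ and some $1\leq l\leq l_0$. This contradicts $t_0\in T''$.

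So for $t_0\in T''$ the series $a$ is a trigonometric polynomial, and \eqref{bound} gives $|a|\leq cJ$ on $T$. At the identity this reads $\sum_\chi\mu(t_0,\chi)=0$, i.e., $M_{t_0}=0$.

\emph{The contradiction.} Let $f=\prod_i\prod_{l=1}^{l_0}|1-\alpha_i^l|^2$, which vanishes off $T''$. We have shown that $\tilde f^\vee(g)=0$ whenever $M_g\neq0$. Thus $\Theta(\nu^n,\tilde f)=\Theta(\tilde f^\vee,\nu^n)=0$ for all $n$. By \eqref{limit} we get $\int_L\tilde f=0$, which is absurd since $\tilde f$ is continuous, non-negative and non-zero.
\end{proof}

\begin{corollary}
If a compact Lie group has an ergodic action of full multiplicity on a factor, then its identity component is a torus.
\end{corollary}
\begin{proof}
The action corresponds to a unitary fiber functor \cite{landstad,w2,nt}. If this functor factors through $L'$, then the action is induced from $L'$ and $L^\infty(L/L')$ lies in the center. So for a factor $L'=L$.
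\end{proof}

\begin{proposition}\label{liecase}
If $K$ is a compact Lie group and $F,G$ are finite modules over $\Rep K$, then $H(F,G)$ is noetherian.
\end{proposition}
\begin{proof}
The algebra is the product of the algebras attached to pairs of indecomposable summands. So by Theorem \ref{toral} we may assume that $F=F'\circ\Res_{L_1}$ and $G=G'\circ\Res_{L_2}$, where $L_1^0$ and $L_2^0$ are tori. Let $\omega$ denote the forgetful functor of any of these groups, so that $\Oc(K)=H(\omega,\omega)$. With $e_a,e^a$ dual bases of a representation $V$ of $K$, the formula
$$[\phi|v]\mapsto\sum_{a,b}[\phi|e_a]\ot[e^a|e_b]\ot[e^b|v]$$
defines an algebra map
$$H(F,G)\to\big(H(F',\omega)\ot\Oc(K)\ot H(\omega,G')\big)^{L_1\times L_2}.$$
It is bijective, since by Schur's lemma $(V\ot H(\omega,G'))^{L_2}\simeq G'(V)$ and $(H(F',\omega)\ot V^*)^{L_1}\simeq F'(V)^*$.

The action of $L_2^0$ grades $H(\omega,G')$ by a lattice. The neutral component is finite dimensional, as it involves only representations of $L_2/L_2^0$. The grading is strong. Indeed, given a weight, choose $\phi\in V^*$ of that weight and $\psi\in\bar V^*$ of the opposite weight with $(\phi\ot\psi)r=1$. Writing $G'(r)(1)=\sum v_k\ot w_k$ we get $\sum[\phi|v_k][\psi|w_k]=1$.

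The same holds for $H(F',\omega)$. So the triple tensor product is strongly graded by a lattice, with neutral component a finite module over $\Oc(K)$. It is therefore noetherian, and so is its algebra of invariants.
\end{proof}

\section{Categories of polynomial growth.}\label{growth}
For a set $S\subset\Irr\Cc$ let $|S|=\sum_{Y\in S}d_Y^2$. For $X\neq0$ let $XS$ be the set of simple summands of the $XY$ with $Y\in S$. Then
\begin{equation}\label{size}
|S|\leq|XS|,
\end{equation}
and likewise for $SX$. Indeed, $d_X|S|=\sum_{Y\in S}\sum_Zd_YN_{XY}^Zd_Z$, while $\sum_Yd_YN_{XY}^Z=d_Xd_Z$ when $Y$ runs over all simple objects.

Suppose that $\Cc$ is generated by an object $X\simeq\bar X$ containing $\one$. Let $B_n$ be the set of simple summands of $X^n$, let $\ell(Y)$ be the least $n$ with $Y\in B_n$, and put $b(n)=|B_n|$. We say that $\Cc$ has \emph{degree at most $D$} if it has such a generator and $b(n)=O(n^D)$. This does not depend on $X$. If $\Irr\Cc$ is infinite then $b(n)\geq n$.

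The property passes to ${_A\Cc_A}$. Indeed, take $X\succ A$. The bimodule $AXA$ is a generator, its $n$-th power is a summand of $AX^{2n}A$, and the bimodule $AYA$ has dimension $d_Ad_Y$. So the new growth function is at most $d_A^2\,b(2n)$.

\subsection{Gradings.}
The first Lemma follows the argument of Milnor and Rosset \cite{rosset} for groups.

\begin{lemma}\label{gradings}
Let $\Cc$ have degree at most $D$ and be graded by a group $U$. Then $U$ is finitely generated and virtually nilpotent. The category $\Cc_e$ has degree at most $D$, and at most $D-1$ if $U$ is infinite.
\end{lemma}
\begin{proof}
The degrees of the objects of $B_n$ form a ball in $U$ with at most $b(n)$ elements, so Gromov's theorem applies. Using a subnormal series we may assume that $U$ is finite or $U=\mathbb{Z}$. Choose non-zero $T_u\in\Cc_u$ with $T_e=\one$. For $U=\mathbb{Z}$ take $T_n=T^n$ and $T_{-n}=\bar T^n$ for $n\geq0$, where $T=T_1$. Inserting $\one\prec\bar T_uT_u$ into words in the generators, we see that $\Cc_e$ is generated by the objects $T_uG\bar T_{ug}$, where $G\in B_1$ has degree $g$. This settles the finite case.

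Let $U=\mathbb{Z}$ and $Y=\bigoplus_{G\in B_1}G\bar T_g$, which contains $\one$. As $T_{n+g}\prec T_nT_g$, the objects $T_nY\bar T_n$ generate $\Cc_e$. Let $\Dc_n$ be generated by the $T^jY\bar T^j$ with $0\leq j\leq n$. Since $TZZ'\bar T\prec(TZ\bar T)(TZ'\bar T)$ we have $T\Dc_n\bar T\subset\Dc_{n+1}$. So the chain $\Dc_n$ is either eventually constant or strictly increasing.

In the second case choose simple $Z_j\prec T^jY\bar T^j$ outside $\Dc_{j-1}$, and put $S_0=\{\one\}$ and $S_j=S_{j-1}\cup S_{j-1}Z_j$. The union is disjoint because $S_{j-1}$ lies in $\Dc_{j-1}$. So $|S_j|\geq2^j$ by \eqref{size}, whereas $S_j\subset B_{cj^2}$ for a constant $c$. This is impossible. The same argument applies to $\bar T$, so $\Cc_e$ is finitely generated.

Finally, if $B'_n$ are the balls of $\Cc_e$, then the sets $T^jB'_n$ with $0\leq j<n$ are disjoint and lie in some $B_{cn}$. So $n|B'_n|\leq b(cn)$.
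\end{proof}

\subsection{A non-split extension in the center.}
Let $\Zc(\Cc)$ be the Drinfeld center of $\Cc$, where the half-braidings $c_Y:Y\ot V\to V\ot Y$ are not required to be unitary. Objects with a unitary half-braiding are semisimple in $\Zc(\Cc)$.

A \emph{derivation} on $(V,c)$ is a natural family $\rho_Y:Y\ot V\to Y$ with
\begin{equation}\label{leibniz}
\rho_{YY'}=1\ot\rho_{Y'}+(\rho_Y\ot1)(1\ot c_{Y'}).
\end{equation}
It is \emph{inner} if $\rho_Y=(\eta^*\ot1)c_Y-1\ot\eta^*$ for some $\eta:\one\to V$. A derivation is the off-diagonal entry of a half-braiding on $V\oplus\one$. It thus gives an exact sequence $0\to\one\to\tilde V\to V\to0$ in $\Zc(\Cc)$, which splits if and only if $\rho$ is inner.

In the next proof, the construction of a harmonic derivation follows the construction of harmonic cocycles on groups, see \cite{ozawa}. The second moment argument follows \cite{eo}.

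\begin{proposition}\label{harmonic}
Let $\Cc$ have degree at most $D$ and infinitely many simple objects. Then some simple $V\in\Zc(\Cc)$ with a unitary half-braiding carries a derivation that is not inner.
\end{proposition}
\begin{proof}
We use Hilbert sums $V=\bigoplus_{Y\in\Irr\Cc}H_Y\ot Y$ with bounded morphisms, as in \cite{ny}, and the trace $\Tr_V=\sum_Yd_Y\Tr_{H_Y}$. The letter $E$ denotes the normalized partial trace over a power of $X$, on whichever side of $V$ that power stands. A unitary half-braiding on $V$ gives an operator $P\eta=E(c_X(1\ot\eta))$ on $\Hom(\one,V)$. For a derivation put
$$a_n=\rho_{X^n}^*,\qquad\psi_n=a_n^*a_n\in\End(X^n),\qquad a'=c_Xa_1.$$
Call $\rho$ \emph{harmonic} if $E(a_1)=0$ and $E(a')=0$. For the inner derivation given by $\eta$ we have
\begin{equation}\label{inner}
E(a_1)=P^*\eta-\eta,\qquad E(a')=\eta-P\eta,\qquad\tr\psi_1=2\,\mathrm{Re}\langle\eta-P\eta,\eta\rangle.
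\end{equation}
In particular a harmonic inner derivation is zero.

\emph{A harmonic derivation.} By \cite{ny} the object $V_{reg}=\bigoplus_{Y\in\Irr\Cc}Y\bar Y$ has a unitary half-braiding for which $\Hom(\one,V_{reg})=\ell^2(\Irr\Cc)$ and $P$ has the symmetric matrix $N_{XY}^Z/d_X$. For $f=(\phi(Y)d_Y)_Y$ we have
$$\langle(1-P)f,f\rangle=\frac1{2d_X}\sum_{Y,Z}N_{XY}^Z\,d_Yd_Z\,|\phi(Y)-\phi(Z)|^2.$$
As $\Irr\Cc$ is infinite, $1$ is not an eigenvalue of $P$. By polynomial growth there is a $c_0$ with $b(2R)\leq c_0b(R)$ for infinitely many integers $R$. For these $R$ the function $\phi=\max(2R-\ell,0)$ yields, after normalization, a unit vector $f_R$ supported on $B_{2R}$ with
\begin{equation}\label{test}
\langle Pf_R,f_R\rangle\geq1-c_0/R^2.
\end{equation}
So $1$ is in the spectrum of $P$. Choose $\eta_k$ in the spectral subspace of $[1-1/k,1)$ with $\langle(1-P)\eta_k,\eta_k\rangle=1/2$. Then $(1-P)\eta_k\to0$.

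The corresponding inner derivations have $\tr\psi_1=1$, so by \eqref{leibniz} they are uniformly bounded on each object. Let $V$ be obtained from $V_{reg}$ by replacing each multiplicity space with its ultrapower along a fixed free ultrafilter. This operation commutes with tensoring by objects of $\Cc$, so $V$ inherits a unitary half-braiding. By \eqref{inner} the limit of our derivations is a harmonic derivation $\rho$ on $V$ with $\tr\psi_1=1$.

\emph{A summand in $\Cc$.} By \eqref{leibniz}, $a_{n+1}=1\ot a_1+(1\ot c_X^*)(a_n\ot1)$. Induction gives $E(a_n)=0$. So the finite rank operators $Q_n=E(a_na_n^*)\in\End V$ satisfy
$$Q_{n+1}=Q_1+\Phi(Q_n),\qquad\Phi(Q)=E\big(c_X^*(Q\ot1)c_X\big).$$
On the Hilbert space of the $Q$ with $\Tr_V(Q^*Q)<\infty$, the map $\Phi$ is an isometry followed by an orthogonal projection. It is thus a contraction, and its fixed points satisfy $c_X^*(Q\ot1)c_X=1\ot Q$. By the mean ergodic theorem $Q_n/n$ converges to a positive fixed point $Q_\infty$, which commutes with the half-braiding since $X$ generates $\Cc$.

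Suppose that $Q_\infty\neq0$. An eigenprojection $p$ for a positive eigenvalue has finite trace, so it cuts out an object of $\Zc(\Cc)$. The restriction of $\rho$ to this object is non-zero, because $\Tr_V(pQ_n)\neq0$ for large $n$. Its restriction to some simple summand is then non-zero and harmonic, hence not inner, and we are done.

\emph{The case $Q_\infty=0$ is impossible.} Put $\kappa_n=(a_n^*\ot1)(1\ot a')\in\End(X^{n+1})$. Then
$$\psi_{n+1}=\psi_n\ot1+1\ot\psi_1+\kappa_n+\kappa_n^*.$$
The partial trace of $\kappa_n$ over the last factor vanishes, as $E(a')=0$. If $Q_\infty=0$ then also
$$\tr(\kappa_n\kappa_n^*)=\Tr_V\big(E(a'a'^*)\,Q_n\big)=o(n).$$
Hence $\tr\psi_n=n$ and $\tr\psi_{n+1}^2=\tr\psi_n^2+2n+o(n)$, and so
\begin{equation}\label{variance}
\tr\big((\psi_n/n-1)^2\big)\to0.
\end{equation}
By naturality $\psi_n$ acts on the $Y$-isotypic part of $X^n$ by the scalar $\|\rho_Y\|^2$. By \eqref{leibniz} this scalar is at most $c_1\ell(Y)^2$, where $c_1=\|\rho_X\|^2$. Let $p_n(Y)$ be the normalized trace of the projection onto that part.

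On $\ell^2(\Irr\Cc)$ we have $P^n=\sum_Yp_n(Y)P_Y$, where $P_Y$ is the contraction given by multiplication by $Y/d_Y$. Moreover $\langle P_Yf_R,f_R\rangle=0$ unless $Y\in B_{4R}$. So for even $n$, \eqref{test} and Jensen's inequality give
$$p_n(B_{4R})\geq\langle P^nf_R,f_R\rangle\geq(1-c_0/R^2)^n$$
for large $R$ in our sequence. Take $n=mR^2$ with $m\geq32c_1$ a fixed even integer. Then $\psi_n/n\leq1/2$ on a projection whose trace stays bounded away from $0$ as $R\to\infty$. This contradicts \eqref{variance}.
\end{proof}

\subsection{Splitting off a Lie group.}
The existence of a non-split extension severely restricts $V$.

\begin{lemma}\label{symmetric}
In Proposition \ref{harmonic}, after replacing $\Cc$ with some ${_A\Cc_A}$, we may assume the following. The subcategory $\Sc\subset\Cc$ generated by $V$ is $\Rep K$ for a connected compact Lie group $K$, and $c_N$ is the flip for $N\in\Sc$.
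\end{lemma}
\begin{proof}
Let $m$ denote the double braiding of $\Zc(\Cc)$. The morphism $m_{\tilde V,V}-1$ vanishes on $\one\ot V$, so it gives a lift $VV\to\tilde VV$ of $m_{V,V}-1$. By duality the corresponding morphism $VV\bar V\to V$ lifts to $\tilde V$. Its source is semisimple and its target is simple, so if it were non-zero the extension would split. Thus $m_{V,V}=1$. In the same way $\theta_{\tilde V}-1$, where $\theta$ is the twist, lifts the scalar $\theta_V-1$. So $\theta_V=1$.

Hence the braiding is a symmetry on the tensor words in $V$ and $\bar V$. A half-braiding is natural for all morphisms of $\Cc$ in one variable, and by symmetry ours is natural in both. It therefore extends to a unitary symmetry on $\Sc$ with trivial twist. By \cite{dr} we have $\Sc=\Rep K$ for a compact group $K$, which is a Lie group as $V$ is faithful.

Let $A\in\Sc$ be the algebra of functions on $K/K^0$. The functor $V\mapsto A\ot V$ is an equivalence $\Zc(\Cc)\simeq\Zc({_A\Cc_A})$ by \cite{schauenburg}. The new half-braiding of a bimodule $Y$ is again $c_Y$, so it is unitary. The bimodule $A\ot V$ generates the category of symmetric $A$-bimodules in $\Sc$, which is $\Rep K^0$ with its usual flip.
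\end{proof}

\begin{proposition}\label{reduction}
Let $\Cc$ have degree at most $D$ and infinitely many simple objects. After replacing $\Cc$ with some ${_A\Cc_A}$ we have
$$(\Cc_{ad})_{ad}\simeq\Rep K\boxtimes\Dc,$$
where $K$ is a compact Lie group and $\Dc$ has degree at most $D-1$.
\end{proposition}
\begin{proof}
Let $V$, $\rho$ and $\Sc=\Rep K$ be as in Lemma \ref{symmetric}. Suppose first that $K$ is trivial. Then $\tilde V$ is a multiple of $\one$ in $\Cc$, and its half-braiding assigns to each simple $Y$ an invertible matrix $c_Y$, with $c_Z=c_Yc_{Y'}$ for $Z\prec YY'$. This is a representation of the universal grading group. It is not semisimple, so the group is infinite, and Lemma \ref{gradings} finishes the proof. From now on $K$ is non-trivial.

\emph{The derivation on $\Sc$.} For $v\in V$ the maps $\rho_N(-\ot v)$, $N\in\Sc$, are natural and satisfy the Leibniz rule. So they are given by an element $\beta(v)$ of the complexified Lie algebra $\mathfrak k$ of $K$, and $\beta:V\to\mathfrak k$ is equivariant.

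For simple $Y\in\Cc$ let $B$ be the largest subobject of the Q-system $\bar YY$ that lies in $\Sc$. It is a finite dimensional C$^*$-algebra with an ergodic action of the connected group $K$, hence a matrix algebra. So $\mathfrak k$ acts on $B$ by commutators with the values of an equivariant map $\pi:\mathfrak k\to B$. We have a right action $\lambda:YB\to Y$ and a left action $\lambda':B\bar Y\to\bar Y$, and $\Hom(YN,Y)=\Hom_K(N,B)$ for $N\in\Sc$. In particular $\rho_Y=\lambda(1\ot\phi_Y)$ for a unique $\phi_Y:V\to B$. The naturality of $\rho$ with respect to $\lambda$, together with \eqref{leibniz}, gives
$$\beta(v)\cdot x=x\phi_Y(v)-\phi_Y(v)x,\qquad x\in B.$$
Thus $\phi_Y+\pi\beta$ is equivariant and scalar valued. It therefore vanishes on the sum $V'$ of the non-trivial isotypic components of $V$.

Let $V_1=\bigcap_Y\ker\phi_Y$, the largest subobject on which $\rho$ vanishes. By \eqref{leibniz}, $c_{Y'}$ maps $Y'\ot V_1$ into $V_1\ot Y'$. Since $V$ is simple in $\Zc(\Cc)$ and $\rho\neq0$, we get $V_1=0$. So $\beta$ embeds the faithful representation $V'$ as an ideal of $\mathfrak k$. It follows that $K$ has trivial center and that $\beta$ is onto. Consequently $\Sc_{ad}=\Sc$, and $\rho_N\neq0$ for each non-trivial simple $N\in\Sc$.

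\emph{The kernel of the derivation.} The evaluation $Y\bar Y\to\one$ is $B$-balanced and $\rho_\one=0$. So naturality and \eqref{leibniz} give
\begin{equation}\label{conjugate}
\rho_{\bar Y}=-\lambda'(\phi_Y\ot1)c_{\bar Y},\qquad
\rho_{Y\bar Y}=(\lambda\ot1-1\ot\lambda')(1\ot\phi_Y\ot1)(1\ot c_{\bar Y}).
\end{equation}
Hence the objects on which $\rho$ vanishes form a subcategory $\Kc$. The only simple object in both $\Sc$ and $\Kc$ is $\one$, so by Frobenius reciprocity
\begin{equation}\label{free}
\Hom(NY,N'Y')=\Hom(N,N')\ot\Hom(Y,Y'),\qquad N,N'\in\Sc,\quad Y,Y'\in\Kc.
\end{equation}
Every $N\in\Sc$ is a summand of a sum $W$ of words in $V$ and $\bar V$, and such a $W$ has a half-braiding, still denoted by $c$. So the direct sums of the objects $NY$ form a subcategory $\Sc\Kc$.

We claim that $Y\bar Y\in\Sc\Kc$ for every simple $Y\in\Cc$. By \eqref{conjugate} and naturality, the quotient $Y\ot_B\bar Y$ lies in $\Kc$. Since $B$ is a matrix algebra, the free bimodule $B\ot B$ is isomorphic to $B\ot N$ with both actions on the first factor, for some $N\in\Sc$. Choose $W\succ N$ as above. Then
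$$Y\bar Y=Y\ot_B(B\ot B)\ot_B\bar Y\prec(Y\ot W)\ot_B\bar Y\simeq W\ot(Y\ot_B\bar Y).$$
The last isomorphism is induced by $c_Y$, which is right $B$-linear because $c$ is natural and $c_B$ is the flip. This proves the claim, and so $\Cc_{ad}\subset\Sc\Kc$.

\emph{The product decomposition.} Let $Y\in\Kc$ be simple and $\xi\in\Hom(\one,W)$. By \eqref{free}, $c_Y(1\ot\xi)=g_Y(\xi)\ot1$ for an operator $g_Y$ on $\Hom(\one,W)$. Naturality gives $g_Z=g_Yg_{Y'}$ for $Z\prec YY'$, so $g_Y=1$ for $Y\in\Kc_{ad}$. Thus for $Y\in\Kc_{ad}$ the unitary $c_Y:YW\to WY$ is natural for all morphisms $\one\to W$ of $\Cc$, and by duality for all morphisms $W\to W'$. It extends to natural unitaries $YN\to NY$ for $N\in\Sc$, multiplicative in both variables. With \eqref{free} this shows that $\Sc\Kc_{ad}\simeq\Sc\boxtimes\Kc_{ad}$.

We now have
$$\Sc\subset(\Cc_{ad})_{ad}\subset(\Sc\Kc)_{ad}\subset\Sc\boxtimes\Kc_{ad}.$$
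So $(\Cc_{ad})_{ad}=\Sc\boxtimes\Dc$, where $\Dc=(\Cc_{ad})_{ad}\cap\Kc$. By Lemma \ref{gradings} this product has degree at most $D$; in particular $\Dc$ is finitely generated. Growth functions multiply under $\boxtimes$ and $\Irr\Sc$ is infinite, so $\Dc$ has degree at most $D-1$.
\end{proof}

\section{The noetherian property.}\label{final}
A finite module over a product of categories need not be a product of modules. For this reason we carry the Lie factors along through the induction.

\begin{proposition}\label{induction}
Let $L$ be a compact Lie group and let $\Cc$ have degree at most $D$ for an integer $D\geq0$. Then $H(F)$ is noetherian for every finite module $F$ over $\Rep L\boxtimes\Cc$.
\end{proposition}
\begin{proof}
If $\Irr\Cc$ is finite, and in particular if $D=0$, apply Proposition \ref{liecase} and Lemma \ref{operations}(3). Otherwise we argue by induction on $D$, for all $L$ at once. By Lemma \ref{operations}(1), applied to the Q-system $\one\boxtimes A$, we may assume that $\Cc$ satisfies the conclusion of Proposition \ref{reduction}. In the chain
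$$\Rep(L\times K)\boxtimes\Dc\ \subset\ \Rep L\boxtimes\Cc_{ad}\ \subset\ \Rep L\boxtimes\Cc$$
each category is the neutral component of a grading of the next. By Lemma \ref{gradings} the grading groups are finitely generated and virtually nilpotent, hence polycyclic-by-finite. The restriction of $F$ to the first category has a noetherian algebra by induction. Now apply Lemma \ref{operations}(2) twice.
\end{proof}

\begin{theorem}\label{main}
Let $H$ be the Hopf algebra of a compact matrix quantum group of Kac type. If $H$ has finite Gelfand-Kirillov dimension, then $H$ is left and right noetherian.
\end{theorem}
\begin{proof}
Let $\Cc$ be the category of finite dimensional unitary $H$-comodules and $F$ the forgetful functor, so that $H=H(F)$. In the Kac case $d_Y=\dim F(Y)$. So by the Peter-Weyl decomposition, $b(n)$ is the dimension of the span of the products of $n$ coefficients of the generator $X$. Thus $\Cc$ has degree at most $D$ for any integer $D$ exceeding the Gelfand-Kirillov dimension. Proposition \ref{induction}, with $L$ trivial, shows that $H$ is left noetherian. The antipode is an anti-automorphism, so $H$ is right noetherian as well.
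\end{proof}

\begin{remark}
The Kac condition enters only through the equality $d_Y=\dim F(Y)$. Without it the intrinsic dimensions can grow exponentially while $H$ grows polynomially, as happens for $SU_q(2)$ with $0<q<1$. Section \ref{growth} does not apply to such examples.
\end{remark}

\end{document}
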